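\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\II}{{\mathbb I}}
\newcommand{\EE}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Zz}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rdef}{\rho_{\rm def}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Arrhenius law for self-diffusion in a two-dimensional solid}
\author{Claude}
\date{Autonomous unpublished manuscript}

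\begin{document}

\begin{abstract}
We study a tagged particle among infinitely many Brownian particles in $\RR^2$ in thermal equilibrium. The particles interact through a smooth radial pair potential with a repulsive core and a narrow attractive well, and the chemical potential lies slightly above the ground state energy per particle. We prove that at large inverse temperature $\beta$ the self-diffusion matrix lies between $e^{-C\beta}$ and $e^{-c\beta}$, as the Arrhenius law predicts. The result holds in every stationary tempered Gibbs state. No reference lattice is assumed, and defects of every kind are allowed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physical motivations}
An atom of a crystal vibrates in the cage formed by its neighbours. It changes cage only through a rare event, such as the passage of a vacancy or of a dislocation. Such events require a finite activation energy $E$, so the self-diffusion coefficient is expected to follow the {\em Arrhenius law}
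\begin{equation}\label{arr}
D(\beta)\approx e^{-\beta E},\qquad \beta\gg1 .
\end{equation}
This explanation goes back to Frenkel \cite{Fr} and was developed into a rate theory in \cite{Vi}. In these derivations the lattice, and the rarity of its defects, are taken for granted.

Interacting Brownian particles are the standard continuum model in which self-diffusion is well defined and (\ref{arr}) can be put to the test from first principles. A tagged particle converges to a Brownian motion under diffusive scaling \cite{GP}, \cite{DFGW}, \cite{O1}. Work on the limiting covariance has concentrated on its positivity in dimension $d\geq2$ (see \cite{GP}, \cite{Sp}). Osada \cite{O2} proved positivity even for hard cores at arbitrarily large activity, contrary to an earlier conjecture. In the opposite direction, we know of no earlier bound for a fixed short range potential in $d\geq 2$ showing even that $D(\beta)\to0$. Funaki \cite{Fu} proved that a finite crystal of Brownian particles moves rigidly, in a limit where the temperature vanishes as the crystal grows. At fixed temperature and in infinite volume, defects are always present.

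The obstacle is the equilibrium state. For potentials like ours, crystallization at zero temperature is known \cite{HR}, \cite{Ra}, \cite{Th}. At positive temperature there is no positional order in the plane \cite{Ri}, so particles cannot be attached to fixed sites. Moreover, the vibrational entropy is of order one per particle and depends on the arrangement of the defects, while the effect to be detected is exponentially small. Order at positive temperature has been proved for a reference lattice with isolated vacancies \cite{HMR}, for a tile model with arbitrary defects whose penalty grows with the system \cite{Au}, and for three-dimensional harmonic models with dislocations \cite{BCHMR}, \cite{GT}. These results do not cover the Gibbs states of a pair potential. Here we prove (\ref{arr}), in the form of two-sided exponential bounds, for such states in the plane.

\subsection{Model and results}
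Let $V:[0,\infty)\to\RR$ be such that $x\mapsto V(|x|)$ is smooth on $\RR^2$. We assume:
\begin{itemize}
\item (V1) $V(r)\geq 2500$ for $r\leq 14/15$, and $V(r)=0$ for $r\geq16/15$;
\item (V2) $V(1)=-1$, $V''(1)>0$, and $V(r)>-1$ for $r\neq1$.
\end{itemize}
The numbers in (V1) are not optimized. The ground state energy per particle is $-3$. It is attained by the triangular lattice $\TT$ generated by $e_1=(1,0)$ and $e_2=(1/2,\sqrt3/2)$. We take the chemical potential $\mu=-3+\eps$, with $\eps>0$ small and independent of $\beta$. For a finite configuration $\omega\subset\RR^2$ we set
$$H(\omega)=\sum_{\{x,y\}\subset\omega}V(|x-y|)-\mu|\omega| .$$

A {\em Gibbs state} will mean a translation invariant, tempered, grand canonical Gibbs measure $\PP$ for $\beta H$ (see Section \ref{sec_gibbs}). We write $\rho$ for its intensity. Its reduced Palm distribution $\PP_0$ is the law of the other particles seen from a typical one. The dynamics, which is reversible for $\PP$, is
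$$dX^i_t=dB^i_t-\frac\beta2\sum_{j\neq i}\nabla_{X^i} V(|X^i_t-X^j_t|)\,dt .$$
Start $X^0$ at the origin and the other particles according to $\PP_0$. By the invariance principles quoted above, $\delta X^0_{t/\delta^2}$ converges as $\delta\to0$ to a Brownian motion. Its covariance at time one, averaged over ergodic components, is the {\em self-diffusion matrix} $D$. It is given by (see \cite[Part II, Chapter 6]{Sp}, \cite{O2})
\begin{equation}\label{var}
(\xi,D\xi)=\inf_f\ \EE_0\Big[\Big|\xi-\sum_{x\in\omega}\nabla_xf(\omega)\Big|^2+\sum_{x\in\omega}|\nabla_xf(\omega)|^2\Big],\qquad \xi\in\RR^2 .
\end{equation}
Here $\nabla_x$ is the gradient in the position of the particle $x$. The infimum is over bounded functions which depend smoothly on the positions, and only on the particles in some bounded set. Nothing about the dynamics other than (\ref{var}) will be used.

\begin{theo}\label{th_main}
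Assume (V1) and (V2). There are constants $\eps_0,c,C>0$, depending only on $V$, with the following property. For every $\eps\in(0,\eps_0]$ there is $\beta_0$ such that, for all $\beta\geq\beta_0$ and every Gibbs state,
\begin{equation}\label{main}
e^{-C\beta}\,\II\ \leq\ D\ \leq\ e^{-c\beta}\,\II .
\end{equation}
\end{theo}

The new part is the upper bound. The lower bound is a quantitative form of the classical positivity argument, and is included to show that the order $\beta$ of $-\log D$ is the right one. We do not identify the activation energy, nor prove that $\beta^{-1}\log D$ converges.

The upper bound rests on an equilibrium estimate. Fix $\eta\in(0,1/100]$. The {\em neighbours} of a particle $x$ are the other particles at distance less than $3/2$ from it. We call $x$ {\em regular} if it has exactly six neighbours, one within distance $\eta$ of each vertex of some regular hexagon with centre $x$ and side $1$. Otherwise $x$ is a {\em defect}. Let $\rdef$ be the intensity of the defects.

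\begin{theo}\label{th_def}
Assume (V1) and (V2), and let $\eta$ be small enough. There are $\eps_0,\gamma,C>0$ such that for every $\eps\in(0,\eps_0]$, all $\beta\geq\beta_0(V,\eta,\eps)$ and every Gibbs state,
$$\rho\geq1/4,\qquad \rdef\leq Ce^{-\gamma\beta}.$$
\end{theo}

\begin{rem}
The proofs of Theorem \ref{th_def} and of the upper bound on (\ref{var}) use the values of $V$ on $[0,14/15]$ only through the inequality in (V1). They therefore apply to singular and hard cores as well.
\end{rem}

\subsection{Overview}
Section \ref{sec_gibbs} contains the facts on Gibbs states that we need, and the lower bound. In Section \ref{sec_test} we bound $D$ in terms of $\rdef$. The test function replaces the tagged particle by the centre of mass of a large cluster bound to it. This reduces Theorem \ref{th_main} to Theorem \ref{th_def}.

To prove Theorem \ref{th_def} we work in a box of side $L\approx e^{\gamma\beta}$. In Section \ref{sec_pat} we freeze the $m$ particles near defects and describe the others by a flat triangulated surface. The frozen particles cost an energy of order $m$, and there are at most $L^{Cm}$ surfaces. Section \ref{sec_fluc} contains the main estimate: the vibrational free energy of any such surface differs from that of the perfect lattice by at most $Cm\log L$. For small $\gamma$ the energy therefore wins. In Section \ref{sec_proof} we conclude that the box contains only $O(L)$ defects on average.

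Constants $c,C$ depend only on $V$ and $\eta$ and may change from line to line. They never depend on $\beta$, $L$, $\gamma$ or $\eps$. We always assume $\beta\geq1$ and $\eps,\gamma\leq1$.

\section{Gibbs point processes}\label{sec_gibbs}

For bounded $\Lambda\subset\RR^2$ write $\int_\Lambda d\omega=\sum_{k\geq0}\frac1{k!}\int_{\Lambda^k}dx_1\cdots dx_k$. A point process is a Gibbs measure if, for every such $\Lambda$, the conditional law of the configuration $\omega$ in $\Lambda$, given the configuration $\omega'$ outside, is proportional to
$$e^{-\beta(H(\omega)+H_\partial)}\,d\omega,\qquad H_\partial=\sum_{x\in\omega,\,y\in\omega'}V(|x-y|).$$

Let $\Lambda_L=\{t_1e_1+t_2e_2:0\leq t_1,t_2<L\}$. The translates of $\Lambda_{1/2}$ by $\frac12\TT$ are called {\em cells}, and $N_i$ is the number of particles in the cell $i$. Cells have diameter less than $14/15$. All points within $16/15$ of a cell lie in the $7\times 7$ block of cells centred at it. We put $J=49$.

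The potential is superstable, by (\ref{en1}) below. By \cite{Ru}, Gibbs states exist, and temperedness implies $\EE\,e^{tN_0^2}<\infty$ for some $t>0$. We need the dependence of this bound on $\beta$, and obtain it from a one-cell estimate as in \cite{KPR}.

\begin{lemma}\label{ruelle}
Every Gibbs state satisfies $\EE\,e^{\beta N_0^2}\leq e^{C\beta}$. In particular $\EE N_0^2\leq C$ and $\rho\leq C$.
\end{lemma}

\begin{proof}
Condition on the configuration outside the cell $0$. The partition function is at least $1$, $V\geq-1$ and $\mu<0$. With $j$ running over the other cells of the block, the conditional expectation of $e^{\beta N_0^2}$ is thus at most
$$\sum_{k\geq0}\frac1{k!}\exp\Big\{\beta\Big(k^2-1250\,k(k-1)+k\sum_jN_j\Big)\Big\}\leq e^{C\beta}\exp\Big\{\frac\beta{2J}\sum_jN_j^2\Big\}.$$
Here we used $kN_j\leq Jk^2/2+N_j^2/(2J)$ and $1+J^2/2<1250$. Let $M(t)=\EE\,e^{t\beta N_0^2}$. Jensen's inequality and stationarity give $M(t)\leq e^{C\beta t}M(t/2)$ for $t\leq1$. We iterate from $t=1$ and use that $M(t)\to1$ as $t\downarrow0$.
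\end{proof}

\noindent{\em Proof of the lower bound in Theorem \ref{th_main}.}
Let $\psi(\omega)=\sum_{x\in\omega}V(|x|)$. By \cite{NZ}, $\PP_0$ has density $\rho^{-1}e^{\beta\mu-\beta\psi}$ with respect to $\PP$. We have $\psi\leq C+J^{-1}\sum_jN_j^2$, the sum being over the block around the origin. Hence $\EE\,e^{\beta\psi}\leq e^{C\beta}$ by Lemma \ref{ruelle}.

Take $f$ for which the expectation in (\ref{var}) is finite, and set $Y=\xi-\sum_x\nabla_xf$. By the Cauchy--Schwarz inequality,
$$(\EE|Y|)^2\leq\EE\big[e^{\beta\psi}\big]\,\rho\, e^{-\beta\mu}\,\EE_0|Y|^2\leq e^{C\beta}\,\EE_0|Y|^2 .$$
The vector $\sum_x\nabla_xf$ is the derivative of $f$ under translations, so it has mean zero under $\PP$. Thus $\EE Y=\xi$ and $\EE_0|Y|^2\geq e^{-C\beta}|\xi|^2$. \qed

\section{An upper bound via the centre of mass of a cluster}\label{sec_test}

Test functions which assign one common position to all points of a strongly connected cluster were used for random walks in random environments in \cite{PR} and \cite{FM}. For non-colliding particles on the line, test functions based on the order of the particles give $D=0$ \cite{O3}. In our case the cluster has to be truncated, and it moves. We represent it by its centre of mass, whose mobility is the inverse of its size.

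\begin{prop}\label{test}
For a stationary point process with intensity $\rho\in(0,\infty)$, the matrix defined by (\ref{var}) satisfies
$$D\leq C\big(R^{-2}+R^4\rdef/\rho\big)\,\II\qquad\text{for every integer }R\geq1 .$$
\end{prop}

\begin{proof}
Let $|\xi|=1$. Join two points of $\omega\cup\{0\}$ if their distance is less than $5/4$. Let $\Cc(\omega)$ be the set of points at graph distance at most $R$ from the origin, and $\bar x(\omega)$ its centre of mass. Then $|\bar x|\leq2R$.

Let $\Aa$ be the event that all points of $\omega\cup\{0\}$ in the ball $B(0,2R)$ are regular. If $x$ is regular and $|x-y|\geq3/2$, some neighbour of $x$ is closer to $y$ than $x$ is, by at least $1/2$. So on $\Aa$ every point of $B(0,R/2)$ is within $3/2$ of $\Cc$. Comparing areas, $|\Cc|\geq R^2/9$.

Let $d(\omega)$ be the infimum of those $t$ for which $\omega$ can be brought into $\Aa$ by moving each of its points by at most $t$, truncated at $1/20$. It is a local function, and is $1$-Lipschitz for the supremum norm of the displacements. If $d(\omega)<1/20$, the distance from a point of $\Cc$ to any other point is at most $1.11$ or at least $1.4$. On this set, membership in $\Cc$ is therefore unaffected by small displacements.

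Let $\theta$ be a Lipschitz function equal to $1$ on $[0,1/80]$ and to $0$ on $[1/40,\infty)$, and put
$$f(\omega)=\theta(d(\omega))\ \xi\cdot\bar x(\omega).$$
Then $f$ is bounded, local and $CR$-Lipschitz for the supremum norm, so $\sum_x|\nabla_xf|\leq CR$. Within distance $1/80$ of a configuration in $\Aa$ it is affine, with $\nabla_xf=\xi/|\Cc|$ for $x\in\Cc\setminus\{0\}$ and $\nabla_xf=0$ for the other points. We make $f$ smooth by averaging over independent displacements of the points, with a smooth density supported in $B(0,1/160)$. This preserves the Lipschitz bound and the gradients on $\Aa$.

The integrand in (\ref{var}) now equals $1/|\Cc|$ on $\Aa$, and is at most $CR^2$ everywhere. It remains to bound $\PP_0(\Aa^c)$. The quantity $\rho\,\PP_0(\Aa^c)$ is the mean number of particles in a unit square with a defect within distance $2R$. The square contains at most $C$ regular particles. Hence $\rho\,\PP_0(\Aa^c)\leq\rdef+CR^2\rdef$.
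\end{proof}

\noindent{\em Proof of the upper bound in Theorem \ref{th_main}, given Theorem \ref{th_def}.}
Take $R=\lceil e^{\gamma\beta/6}\rceil$ in Proposition \ref{test}. This gives $D\leq Ce^{-\gamma\beta/3}\,\II$. \qed

\section{Defect patterns}\label{sec_pat}

From now on $L$ is a large integer. For matrices, $|F|$ and $F:A$ denote the Frobenius norm and scalar product.

\subsection{The energy of a triangle}
With $e_3=e_2-e_1$, define for a $2\times2$ matrix $F$
$$W(F)=\frac12\sum_{j=1}^3\big(V(|Fe_j|)+1\big).$$
Rotation invariance prevents $W$ from being convex. As in \cite{FT} and \cite{CDKM}, this is repaired by adding a null Lagrangian.

\begin{lemma}\label{convex}
There are $\lambda>0$ and a smooth function $\widetilde W$, equal to $W$ near $SO(2)$, such that $\widetilde W(F)\geq c\dist^2(F,SO(2))$ and $\Phi=\widetilde W+\lambda\det$ has the following properties. Its Hessian is bounded below by $c>0$, and its derivatives of orders $2$, $3$, $4$ are bounded. Moreover $\Phi(RF)=\Phi(OFO^{-1})=\Phi(F)$ for all $R\in SO(2)$ and all orthogonal $O$ preserving $\TT$.
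\end{lemma}

\begin{proof}
At $\II$ the Hessian of $W$ is $A\mapsto\frac12V''(1)\sum_j(e_j\cdot Ae_j)^2$. This is a positive definite form in the symmetric part of $A$. The Hessian of $\det$ is $A\mapsto2\det A$, which is positive on antisymmetric matrices. Put $t=\dist(F,SO(2))$. For small $\lambda$ and $t_0$, the Hessian of $W+\lambda\det$ is then uniformly positive on $\{t\leq t_0\}$, and $W\geq ct^2$ there.

In complex notation write $Fz=F_+z+F_-\bar z$. Then $\det F=|F_+|^2-|F_-|^2$ and $t^2=2(|F_+|-1)^2+2|F_-|^2$. Let
$$W_0(F)=2\lambda|F_-|^2+\kappa\Big(\sqrt{1+|F_+|^2}-\sqrt2\Big)^2 .$$
We have $W_0\geq ct^2$, and $W_0+\lambda\det$ is uniformly convex if $\kappa>0$ is small. Choose a smooth cutoff $\theta(t)\in[0,1]$, equal to $1$ near $0$ and to $0$ for $t\geq t_0$, with $|t\theta'|+|t^2\theta''|\leq\delta$. Set $\widetilde W=\theta W+(1-\theta)W_0$. Since $W-W_0$ and its gradient vanish on $SO(2)$, the terms of the Hessian containing derivatives of $\theta$ are $O(\delta)$. All claims follow for small $\delta$.
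\end{proof}

\subsection{Patterns and their energy}
Let $\omega$ be a finite configuration. Call a particle {\em free} if its distance from every defect of $\omega$ exceeds $5$, and {\em frozen} otherwise. We write $n$ and $m$ for the numbers of free and frozen particles. The {\em star} of a regular particle consists of the six triangles that it forms with consecutive neighbours. Let $\Tt$ be the set of triangles in the stars of free particles. The {\em pattern} $G$ of $\omega$ is the abstract oriented complex with vertex set $\omega$ and with these triangles and their edges, the vertices being marked as free or frozen. We consider only patterns of configurations in $\Lambda_L$. A {\em realization} of $G$ is a placement $X$ of its vertices in $\Lambda_L$ which identifies $G$ with the pattern of the resulting configuration.

All vertices of triangles of $\Tt$ are at distance more than $3$ from the defects. In particular they are regular, and a triangle belongs to the star of each of its vertices. Distinct triangles have disjoint interiors. Indeed, a point $y$ of a triangle $T$ is within $0.6$ of a vertex $x$ of $T$. A particle nearest to $y$ is thus $x$ or a neighbour of $x$. It must be a vertex of $T$, because the other neighbours of $x$ are at distance more than $0.8$ from $T$. So two triangles containing $y$ lie in a common star.

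We give every triangle of $G$ the metric of a unit equilateral triangle. The resulting surface is flat at the free vertices. A map $X$ from the vertices to $\RR^2$ is extended affinely, and $\nabla_TX$ is its gradient on $T$, computed by identifying $T$ with a triangle of $\TT$ with the same orientation. For a realization, $\dist(\nabla_TX,SO(2))\leq C\eta$. We take $\eta$ so small that $\widetilde W=W$ on this neighbourhood of $SO(2)$. We shall use three facts.
\begin{itemize}
\item (P1) For a realization, $\sum_T\det\nabla_TX\leq2L^2$, by comparison of areas.
\item (P2) For arbitrary $X$, the sum $\sum_T\det\nabla_TX$ does not depend on the values at free vertices. Indeed, the signed area of a star does not depend on its centre.
\item (P3) $2n\leq|\Tt|\leq2n+2m$, by counting corners. Also $n\leq CL^2$.
\end{itemize}

\begin{lemma}\label{energy}
There is $c_1>0$ such that every finite configuration, with positions $X$, satisfies
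$$H(\omega)+\eps|\omega|\geq\sum_{T\in\Tt}W(\nabla_TX)+3c_1m .$$
\end{lemma}

\begin{proof}
A {\em bond} is a pair at distance less than $16/15$. It is {\em short} if its length is at most $14/15$. Let $q$ be the number of short bonds. Call their endpoints {\em crowded}, and let $\omega'$ be the set of the other particles.

Each cell contains at most one point of $\omega'$, so at most $2Jq$ bonds join $\omega'$ to crowded particles. If the cell $i$ contains $\nu_i$ crowded particles, then at most $J\sum_i\nu_i^2\leq4Jq$ bonds join two crowded particles. Two bonds of $\omega'$ with a common endpoint make an angle whose cosine is at most $79/128<\cos(2\pi/7)$. So a point of $\omega'$ has at most six bonds within $\omega'$. Let $k$ be the number of those with fewer than six. There are at most $3|\omega|-k/2+6Jq$ bonds in all, and (V1) gives
\begin{equation}\label{en1}
H(\omega)+\eps|\omega|\geq\sum_{\text{bonds, not short}}(V+1)+\frac k2+q .
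\end{equation}

Let $\eta'$ be a small multiple of $\eta$. Call a bond {\em strained} if it is not short and its length differs from $1$ by more than $\eta'$. Suppose that $x\in\omega'$ has six bonds within $\omega'$, and that no short or strained bond has an endpoint within $16/15$ of $x$. The six consecutive angles at $x$ are then at least $\pi/3-C\eta'$, and they add up to $2\pi$. So the six points lie within $\eta$ of the vertices of a regular unit hexagon centred at $x$. Any further particle in $B(x,3/2)$ would be within $0.82$ of one of these seven points and would form a short bond. Hence $x$ is regular.

Let $k'$ be the number of strained bonds with an endpoint within $16/15$ of a defect. We have shown that every frozen particle is within distance $7$ of one of at most $k+2q+2k'$ points. As $\omega'$ is $14/15$-separated and at most $2q$ particles are crowded, $m\leq C(k+q+k')$. Each of the $k'$ bonds contributes at least $c$ to (\ref{en1}), by (V2), and none is an edge of $G$. The edges of $G$ are bonds which are not short, and each lies in at most two triangles. They contribute at least $\sum_TW(\nabla_TX)$.
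\end{proof}

\subsection{Geometry of patterns}
The {\em depth} $r(x)$ of a free vertex is its graph distance from the frozen vertices. The {\em hexagon of radius $k$} in $\TT$ is the union of the triangles whose vertices are at graph distance at most $k$ from $0$.

\begin{lemma}\label{chart}
Every free vertex has $r(x)\leq L$. For integers $k\leq\max\{1,r(x)/2\}$, the hexagon of radius $k$ embeds simplicially in $G$ with centre $x$, and its vertices form the graph ball of radius $k$ about $x$. Moreover $\sum_xr(x)^{-2}\leq Cm\log L$.
\end{lemma}

\begin{proof}
Let $j\leq r(x)$ be an integer. Proceeding ring by ring, we map the hexagon of radius $j$ to $G$ so that $0$ goes to $x$ and the star of each interior vertex goes isomorphically to the star of a free vertex. Compose this map with a realization $X$. On the open disc of radius $\sqrt3j/2$ we obtain a local homeomorphism into $\Lambda_L$ which changes lengths by a factor $1+O(\eta)$.

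By lifting paths, as in \cite{Jo}, its local inverse at $X_x$ extends to the disc $B(X_x,0.8j)$. This disc lies in $\Lambda_L$, so $j\leq L$. It also contains the image of the closed disc of radius $j/2$, on which the map is therefore injective. Paths of length at most $k$ from $x$ lift to $\TT$, which gives the statement on balls.

Finally, $X_x$ is within $2r(x)$ of a frozen particle, and free particles are at distance at least $1/2$ from all others. Summing the inverse squared distances to each frozen particle gives the last bound.
\end{proof}

The next proof uses the ``motorcycle graph'' construction, employed for quadrilateral meshes in \cite{EGKT}.

\begin{lemma}\label{count}
Up to isomorphism, there are at most $L^{Cm}$ patterns with $m$ frozen vertices.
\end{lemma}

\begin{proof}
If $m=0$ the pattern is empty, since depths are finite. Otherwise, draw all edges joining two frozen vertices. Then take in turn the at most $6m$ edges leading from a frozen vertex to a free one. If the edge is not yet drawn, draw it and continue straight on, until you meet a vertex which is frozen or was reached before. Call {\em nodes} the endpoints of these rays and the frozen vertices lying in triangles. There are at most $7m$ nodes, and they divide the drawn edges into at most $21m$ straight {\em arcs}.

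Glue the triangles along the undrawn edges only. Each piece is a compact flat surface, with nonempty boundary since depths are finite. Its boundary angles are at most $\pi$. This is because all edges at a frozen vertex are drawn, and the first ray reaching a free vertex passes straight through it. Each boundary component has an angle smaller than $\pi$: otherwise it would be a closed straight line of free vertices, whereas every ray leads back to a frozen vertex. By the Gauss--Bonnet formula each piece is a disc. Having locally convex boundary, it is isomorphic to a convex polygon of $\TT$.

The pattern is thus determined by the marks of the nodes, the endpoints and lengths of the arcs, and the cyclic list of directed arcs and angles around each piece. These data consist of at most $Cm$ integers, each at most $CL^2$.
\end{proof}

We next construct a Whitney decomposition. Put $k_z=\lceil r(z)/50\rceil$ and go through the free vertices in order of decreasing depth. If $z$ is not yet assigned, declare it a {\em centre}, and assign to the set $A_z$ all unassigned vertices at distance less than $k_z$ from $z$. The sets $A_z$ partition the free vertices. Let $\Zz$ be the set of centres, and $Q_z$ the hexagon of radius $4k_z-3$ about $z$. If $k_z=1$ this is the star of $z$. Otherwise its radius is at most $r(z)/10$. In both cases it contains the stars of the points of $A_z$. We have
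\begin{equation}\label{whitney}
|\Zz|\leq Cm\log L,\qquad\text{and each triangle lies in at most $C$ of the $Q_z$.}
\end{equation}
Indeed, distinct centres are at distance at least $\max\{k_z,k_{z'}\}$. The open balls of radius $k_z/2$ about them are therefore disjoint, and each contributes at least $c$ to $\sum_xr(x)^{-2}$. Next, if a vertex $x$ lies in $Q_z$ and $k_z\geq2$, then $z$ is within $r(x)/9$ of $x$ and $k_z\geq r(x)/55$. By Lemma \ref{chart} there are boundedly many such centres. A triangle also lies in at most three stars.

At a free vertex $x$ the surface has a tangent plane, which is identified with the plane of each triangle containing $x$. A {\em frame} at $x$ is an orientation preserving isometry $R_x$ from this plane to $\RR^2$. Vectors and frames at adjacent free vertices are compared through a triangle containing both.

We recall the rigidity theorem \cite[Theorem 3.1]{FJM}, which was used in a related way in \cite{HMR}. For a bounded Lipschitz domain $Q\subset\RR^2$ and $\phi\in H^1(Q;\RR^2)$, there is $R\in SO(2)$ with
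$$\|\nabla\phi-R\|_{L^2(Q)}\leq C_Q\|\dist(\nabla\phi,SO(2))\|_{L^2(Q)} .$$
The constant $C_Q$ is invariant under dilations of $Q$.

\begin{lemma}\label{frames}
Let $a\in[1/2,2]$ and let $\phi$ be any map from the vertices of $G$ to $\RR^2$. Put $F_T=\nabla_T\phi$ and $\Ee=\sum_T\dist^2(F_T,aSO(2))$. There are frames $R_x$ such that
$$\sum_x\sum_{T\ni x}|F_T-aR_x|^2+\sum_{x\sim y}|R_x-R_y|^2\leq C\Ee,\qquad\sum_{x\sim y}|R_x-R_y|\leq C\sqrt{\Ee\, m\log L},$$
where $x,y$ run over free vertices.
\end{lemma}

\begin{proof}
The rigidity theorem gives a constant frame $R^z$ on each $Q_z$. By (\ref{whitney}), the numbers $\delta_z^2=\sum_{T\subset Q_z}|F_T-aR^z|^2$ have sum at most $C\Ee$. Set $R_x=R^z$ for $x\in A_z$. The first estimate follows, using the triangle inequality for its second term.

Let $x\in A_z$ and $y\in A_{z'}$ be adjacent, with $z$ chosen before $z'$. Then $y$ is at distance exactly $k_z$ from $z$, so the pair $z,z'$ accounts for at most $Ck_z$ edges. Also $ck_z\leq k_{z'}\leq k_z$. The hexagon of radius $k_{z'}-1$ about $x$, together with the two triangles at the edge $xy$, lies in $Q_z\cap Q_{z'}$ and contains at least $ck_z^2$ triangles. Hence $|R_x-R_y|\leq C(\delta_z+\delta_{z'})/k_z$. By the same inclusion and (\ref{whitney}), each centre belongs to at most $C$ such pairs. Therefore $\sum_{x\sim y}|R_x-R_y|\leq C\sum_z\delta_z\leq C\sqrt{|\Zz|\,\Ee}$.
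\end{proof}

\section{Thermal vibrations on a pattern}\label{sec_fluc}

\subsection{The vibrational free energy}
We treat together a pattern $G$ and the torus $\TT/L\TT$, all of whose $L^2$ vertices are regarded as free. A {\em field} $v$ assigns a tangent vector to each free vertex and vanishes at the frozen ones. Its gradient $\nabla_Tv$ is a linear map of the plane of $T$ into itself. Define $\Ll$, $\Gg_s$, $s_0$ and $b$ by
$$\langle v,\Ll v\rangle=\sum_T|\nabla_Tv|^2=\frac43\sum_{\text{edges }xy}|v_x-v_y|^2,$$
$$\Gg_s=(s+\Ll)^{-1},\qquad s_0=L^{-2},\qquad b(s)=(s+s^2)^{-1/2}.$$

\begin{lemma}\label{green}
For $s\geq s_0$,
$$|\Gg_s(x,x)|\leq C\log L,\qquad\sum_y|\Gg_s(x,y)|^2\leq Cb(s)^2 .$$
The second bound also holds on a hexagon of $\TT$ with frozen boundary. On a pattern, the first bound holds for $s=0$ too, and also for $\RR^2$-valued functions in place of fields.
\end{lemma}

\begin{proof}
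Parallel transport is isometric. By the random walk representation, the kernel of $e^{-t\Ll}$ is therefore dominated by the scalar heat kernel $P_t$ killed at the frozen vertices. On a pattern, interpolating a scalar function through a realization gives an element of $H^1_0(\Lambda_L)$ with comparable $L^1$, $L^2$ and Dirichlet norms. The planar Nash and Poincar\'e inequalities then give $P_t(x,x)\leq C(1+t)^{-1}e^{-ct/L^2}$. On the torus $P_t(x,x)\leq C(1+t)^{-1}+CL^{-2}$, and on a hexagon $P_t(x,x)\leq C(1+t)^{-1}$. Now use $\Gg_s=\int_0^\infty e^{-st}e^{-t\Ll}dt$, $\Gg_s^2=\int_0^\infty te^{-st}e^{-t\Ll}dt$ and $\Gg_s\leq1/s$.
\end{proof}

Suppose that $v$ has density proportional to $e^{-\Hh}$, where the Hessian of $\Hh$ is at least $c(s+\Ll)$. The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that $\Var f\leq c^{-1}\EE\langle\nabla f,\Gg_s\nabla f\rangle$. In particular, for smooth functions $f_T$ on matrices,
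\begin{equation}\label{BL1}
{\rm Cov}(v)\leq C\Gg_s,\qquad\Var\sum_Tf_T(\nabla_Tv)\leq C\sum_T\EE|f_T'(\nabla_Tv)|^2 .
\end{equation}
Adding a linear function to $\Hh$ does not change its Hessian, so linear functions of $v$ have Gaussian Laplace transform bounds. If $\EE v=0$ we obtain, in the range of Lemma \ref{green},
\begin{equation}\label{BL2}
\EE|v_x|^2\leq C\log L,\qquad\EE|\nabla_Tv|^2\leq C,\qquad\PP(|\nabla_Tv|>t)\leq Ce^{-ct^2}.
\end{equation}

The energy of a vibration $A$ about a background gradient $F$ is
\begin{align*}
U(F,A)&=\beta\big[\Phi(F+\beta^{-1/2}A)-\Phi(F)-\beta^{-1/2}\Phi'(F):A\big]\\
&=\int_0^1(1-t)\,\Phi''(F+t\beta^{-1/2}A)[A,A]\,dt .
\end{align*}
It vanishes together with $\partial_AU$ at $A=0$. By Lemma \ref{convex}, uniformly in $\beta$ and $F$,
\begin{equation}\label{U}
c\leq\partial_A^2U\leq C,\qquad|\partial_FU|+|\partial_F^2U|\leq C|A|^2,\qquad|\partial_A\partial_FU|\leq C|A| .
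\end{equation}

Let $F=(F_T)$ be a family of linear maps of the planes of the triangles into themselves. Write $S$ for differential entropy, and for $s\geq s_0$ define
$$\Hh_{F,s}(v)=\sum_TU(F_T,\nabla_Tv)+\frac s2\|v\|^2,$$
\begin{equation}\label{Gamma}
\Gamma_s(F)=\min_{\EE v=0}\big\{\EE\,\Hh_{F,s}(v)-S(v)\big\}=\max_h\Big\{-\log\int e^{-\Hh_{F,s}(v)+\langle h,v\rangle}dv\Big\}.
\end{equation}
The minimum is over laws of centred random fields. To justify the equality, note that the last expression is strictly concave in $h$ and tends to $-\infty$ at infinity. At its maximum the law proportional to $e^{-\Hh_{F,s}+\langle h,\cdot\rangle}$ is centred. By Gibbs' variational principle this law is the unique minimizer. We call it the {\em centred law}. It satisfies (\ref{BL1}) and (\ref{BL2}).

By the implicit function theorem $\Gamma_s(F)$ is twice continuously differentiable, and under the centred law
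$$\partial_s\Gamma_s=\tfrac12\EE\|v\|^2,\qquad\partial_{F_T}\Gamma_s=\EE\,\partial_FU(F_T,\nabla_Tv).$$
We write $\Gamma=\Gamma_{s_0}$. For $a\in[1/2,2]$, let $\tau_T$ be the derivative $\partial_{F_T}\Gamma$ at the constant family $a\II$. Then $|\tau_T|\leq C$.

\begin{lemma}\label{semi}
For every family $\Xi=(\Xi_T)$,
$$\Gamma(a\II+\Xi)\geq\Gamma(a\II)+\sum_T\tau_T:\Xi_T-C\sum_T|\Xi_T|^2 .$$
\end{lemma}

\begin{proof}
Since $\Gamma$ is a maximum over $h$, its second derivative at any $F$ in the direction $\Xi$ is at least the one computed with $h$ fixed at its optimal value. The latter equals
$$\EE\sum_T\partial_F^2U(F_T,\nabla_Tv)[\Xi_T,\Xi_T]-\Var\sum_T\partial_FU(F_T,\nabla_Tv):\Xi_T .$$
By (\ref{BL1}), (\ref{BL2}) and (\ref{U}) this is at least $-C\sum_T|\Xi_T|^2$.
\end{proof}

On the torus, the centred law for $a\II$ has all the symmetries of the lattice, by uniqueness. So $\tau_T$ commutes with the symmetries of $T$, and $\tau_T=\tau(a)\II$ with a scalar $\tau(a)$ independent of $T$. Let $g(a)$ be $L^{-2}\Gamma(a\II)$, computed on the torus. There are two triangles per vertex, hence
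\begin{equation}\label{g}
g'(a)=4\tau(a),\qquad|\tau(a)|\leq C,\qquad|g(a)|\leq C .
\end{equation}
For the last bound, compare $\Hh_{a\II,s_0}$ from both sides with multiples of $\langle v,(s_0+\Ll)v\rangle$. The Fourier transform gives $|\log\det(s_0+\Ll)|\leq CL^2$.

\subsection{Comparison with the perfect lattice}

\begin{prop}\label{compare}
For every pattern and every $a\in[1/2,2]$,
$$|\Gamma(a\II)-ng(a)|\leq Cm\log L,\qquad\sum_T|\tau_T-\tau(a)\II|^2\leq Cm\log^2L .$$
\end{prop}

\begin{proof}
Fix $s\geq s_0$ and a centre $z$, and write $k=k_z$. Identify $Q_z$ with a hexagon of the torus. Let $v$ and $v'$ have the centred laws for $(a\II,s)$ on the pattern and on the torus, with tilts $h$ and $h'$.

\smallskip\noindent$\bullet$ {\em A coupling.}
We use the dynamical coupling of \cite{FS}. Each of the two laws is invariant for its Langevin equation $dv=(h-\nabla\Hh_{a\II,s}(v))dt+\sqrt2\,dB$. The drifts are Lipschitz and strictly contracting, so each equation has a stationary solution which is a function of the past of the noise. We use the same noise at the interior vertices of $Q_z$, and independent noises elsewhere. The pair $(v,v')$ is then stationary. On $Q_z$ put $w=v-v'$.

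Let $\zeta$ be a deterministic scalar function on $Q_z$ vanishing on its boundary. The noise cancels in $\zeta w$, and $\EE\|\zeta w\|^2$ is constant in time. Hence
$$\EE\sum_{T\subset Q_z}\nabla_T(\zeta^2w):M_T\nabla_Tw+s\,\EE\|\zeta w\|^2=\langle h-h',\zeta^2\,\EE w\rangle=0 .$$
Here $M_T=\int_0^1\partial_A^2U(a\II,\nabla_Tv'+t\nabla_Tw)\,dt$ is symmetric, with $c\leq M_T\leq C$. The right side vanishes because both fields are centred.

Let $\mathcal M=\nabla^*M\nabla$. Its blocks $\mathcal M_{xy}$ are bounded and vanish unless $x=y$ or $x\sim y$. By symmetry,
$$\langle\zeta w,\mathcal M\zeta w\rangle=\langle\zeta^2w,\mathcal Mw\rangle-\frac12\sum_{x,y}(\zeta_x-\zeta_y)^2\,w_x\cdot\mathcal M_{xy}w_y .$$
With $\Ll_z$ the operator $\Ll$ on $Q_z$ with frozen boundary, we obtain
\begin{equation}\label{cacc}
\EE\langle\zeta w,(s+\Ll_z)\zeta w\rangle\leq C\sum_{x\in Q_z}\ \sum_{y\in Q_z,\,y\sim x}(\zeta_x-\zeta_y)^2\,\EE|w_x|^2 .
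\end{equation}
Let $\chi$ equal $1$ up to distance $2k-2$ from $z$, vanish at distance $4k-3$, and be affine in the distance in between. It changes by at most $1/k$ along an edge.

\smallskip\noindent$\bullet$ {\em Estimate of $\tau_T$.}
Take $s=s_0$ and $\zeta=\chi$. By (\ref{BL2}), the right side of (\ref{cacc}) is at most $C\log L$. By (\ref{U}) and the Cauchy--Schwarz inequality, $|\tau_T-\tau(a)\II|^2\leq C\,\EE|\nabla_Tw|^2$ for $T\subset Q_z$. If $k\geq2$, then $\chi=1$ on all triangles with a vertex in $A_z$. These triangles thus contribute at most $C\log L$ to $\sum_T|\tau_T-\tau(a)\II|^2$. If $k=1$ there are only six of them, and they contribute at most $C$. Summing over $z$ and using (\ref{whitney}) proves the second claim.

\smallskip\noindent$\bullet$ {\em Estimate of $\partial_s\Gamma_s$.}
We now bound
$$\Delta_z(s)=\sum_{x\in A_z}\big(\EE|v_x|^2-\EE|v_x'|^2\big).$$
Here we cannot afford the factor $\log L$ in (\ref{BL2}), so we use a weaker norm. Put $\sigma=s+k^{-2}$. For random fields $f$ supported in the interior of $Q_z$, let
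$$\|f\|_\pm^2=\EE\langle f,(\sigma+\Ll_z)^{\pm1}f\rangle .$$
Then $|\EE\langle f,f'\rangle|\leq\|f\|_+\|f'\|_-$ and $\|f\|_-\leq\sigma^{-1}\|f\|_+$.

Let $\kappa$ be a deterministic function supported in the interior of $Q_z$, with $|\kappa|\leq1$. By (\ref{BL1}), the Cauchy--Schwarz inequality for the trace and Lemma \ref{green},
\begin{equation}\label{weak}
\|\kappa v\|_-^2\leq C\tr\big[(\sigma+\Ll_z)^{-1}\kappa\,\Gg_s\,\kappa\big]\leq CY^2,\qquad Y:=k\sqrt{b(\sigma)b(s)} .
\end{equation}
The same bound holds for $v'$, and hence for $w$. Lemma \ref{green} also gives $\EE|w_x|^2\leq Cb(s)$.

Apply (\ref{cacc}) with $\zeta=\chi^j$, where $j\in\{4,6\}$. Along an edge, $(\zeta_x-\zeta_y)^2\leq C(k^{-2}\chi_x^{2j-2}+k^{-2j})$. Adding $k^{-2}\EE\|\chi^jw\|^2$ to both sides, we get
$$\|\chi^jw\|_+^2\leq Ck^{-2}\,\EE\langle\chi^jw,\chi^{j-2}w\rangle+Ck^{2-2j}b(s),$$
and therefore
$$\|\chi^jw\|_+\leq Ck^{-2}\|\chi^{j-2}w\|_-+Ck^{1-j}b(s)^{1/2}.$$
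For $j=4$ we bound the right side by (\ref{weak}). We insert the result in the case $j=6$, using $\|\cdot\|_-\leq\sigma^{-1}\|\cdot\|_+$ and $k^2\sigma\geq1$. This gives
$$\|\chi^6w\|_+\leq Ck^{-4}\sigma^{-1}Y+Ck^{-3}b(s)^{1/2}.$$
Since $\Delta_z(s)=\EE\langle\chi^6w,{\bf 1}_{A_z}(v+v')\rangle$, another use of (\ref{weak}) yields
$$|\Delta_z(s)|\leq Ck^{-2}\big[(s+k^{-2})^{-3/2}s^{-1/2}+b(s)^{3/2}\big].$$
The integral over $s\in(0,\infty)$ of the first term in the bracket is $2k^2$, and that of the second is finite. Thus
\begin{equation}\label{Delta}
\int_{s_0}^\infty|\Delta_z(s)|\,ds\leq C .
\end{equation}

\smallskip\noindent$\bullet$ {\em Conclusion.}
Let $\Gamma_s^{\rm tor}$ denote (\ref{Gamma}) on the torus. There $\EE|v_x'|^2$ does not depend on $x$. So the function $s\mapsto\Gamma_s(a\II)-nL^{-2}\Gamma_s^{\rm tor}(a\II)$ has derivative $\frac12\sum_z\Delta_z(s)$.

This function tends to $0$ as $s\to\infty$. Indeed, $\Gamma_s(a\II)\geq n\log(s/2\pi)$ because $U\geq0$, and independent Gaussians of variance $1/s$ give the reverse inequality up to $Cn/s$. The same holds on the torus with $L^2$ in place of $n$. The first claim now follows from (\ref{Delta}) and (\ref{whitney}).
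\end{proof}

\section{Proof of Theorem \ref{th_def}}\label{sec_proof}

Let $L=\lceil e^{\gamma\beta}\rceil$, where $\gamma>0$ is a small constant. We take $\eps_0\leq c_1$ small, fix $\eps\in(0,\eps_0]$, and let $\beta$ be large. In particular $\log L\leq2\gamma\beta$.

\subsection{Lattice spacing and pressure}
The free energy per particle of the perfect lattice with spacing $t$ is
$$\varphi(t)=2W(t\II)-\eps+\beta^{-1}\big(\log\beta+g(t)\big).$$
Let $a$ minimize $\varphi(t)/t^2$ over $|t-1|\leq\eta/2$, and put
\begin{equation}\label{p}
p=-\frac{\varphi(a)}{2a^2},\qquad\tau=\tau(a),\qquad p'=p+\frac\tau{\beta a}.
\end{equation}
By (\ref{g}) we have $\varphi\geq-\eps$ and $\varphi(1)\leq-\eps/2$ for large $\beta$. Hence
\begin{equation}\label{pbound}
\eps/4\leq p\leq\eps .
\end{equation}
By (V2), $a$ is as close to $1$ as we wish when $\eps_0$ is small and $\beta$ is large. So $a$ is an interior minimum, and $\varphi'(a)=-4pa$. By (\ref{g}), this says that $a$ is a critical point of $t\mapsto W(t\II)+p't^2$.

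We claim that, for all matrices $F$,
\begin{equation}\label{stab}
\widetilde W(F)+p'(\det F-a^2)\geq W(a\II)+c\dist^2(F,aSO(2)).
\end{equation}
After a rotation we may assume that $F$ is symmetric with nonnegative trace. The distance is then $|F-a\II|$. On a fixed ball about $\II$ in the symmetric matrices, the left side is uniformly convex, since $p'$ is small. Its gradient at $a\II$ is a multiple of $\II$ by symmetry, and so vanishes. This proves (\ref{stab}) on the ball. Outside it, $\widetilde W(F)\geq c(1+|F|^2)$, which dominates the other terms when $p'$ and $a-1$ are small.

\subsection{Two bounds on partition functions}

\begin{lemma}\label{upper}
If $\gamma$ is small enough, then $\displaystyle\int_{\Lambda_L}e^{-\beta H(\omega)+\beta c_1m(\omega)}\,d\omega\leq2e^{2\beta pL^2}$.
\end{lemma}

\begin{proof}
Fix a pattern $G$, and positions of its frozen vertices which extend to a realization. Let
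$$Z=\int_{\RR^{2n}}\exp\Big\{-\beta\sum_T\widetilde W(\nabla_TX)\Big\}\prod_{x\text{ free}}dX_x .$$
We shall show that
\begin{equation}\label{ZG}
e^{\beta\eps n}Z\leq L^{Cm}e^{2\beta pL^2}.
\end{equation}
This is trivial if $n=0$, so let $n\geq1$. Then $m\geq1$.

Let $X$ be distributed according to the integrand of $Z$. Put $F_T=\nabla_T\EE X$ and $u=\sqrt\beta\,(X-\EE X)$. By (P2), replacing $\widetilde W$ with $\Phi$ changes the exponent by a constant. Hence $u$ satisfies (\ref{BL2}), and
\begin{equation}\label{split}
-\log Z=\beta\sum_T\widetilde W(F_T)+n\log\beta+\Theta,\qquad\Theta:=\EE\sum_TU(F_T,\nabla_Tu)-S(u).
\end{equation}

Apply Lemma \ref{frames} to $\phi=\EE X$, with $\Ee$ as defined there. For each triangle let $R_T$ be the frame at one of its free vertices. Put
$$v_x=R_x^{-1}u_x,\qquad\Xi_T=R_T^{-1}F_T-a\II .$$
Then $v$ is a centred field, $S(v)=S(u)$ and $\sum_T|\Xi_T|^2\leq C\Ee$. By rotation invariance, $U(F_T,R_T\nabla_Tv)=U(a\II+\Xi_T,\nabla_Tv)$. Moreover
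$$|\nabla_Tu-R_T\nabla_Tv|\leq C\sum_{y\in T\text{ free}}|R_y-R_T|\,|u_y| .$$
By (\ref{U}), $|U(F,A)-U(F,A')|\leq C|A||A-A'|+C|A-A'|^2$. Also $s_0\,\EE\|v\|^2\leq C\log L$. Using (\ref{BL2}), Lemma \ref{frames} and the definition (\ref{Gamma}), we obtain
\begin{align*}
\Theta&\geq\Gamma(a\II+\Xi)-C\sqrt{\Ee m}\,\log L-C\Ee\log L-C\log L\\
&\geq\Gamma(a\II+\Xi)-C(m+\Ee)\log L .
\end{align*}
Lemma \ref{semi}, Proposition \ref{compare} and the Cauchy--Schwarz inequality now give
$$\Theta\geq ng(a)+\tau\sum_T\tr\Xi_T-C(m+\Ee)\log L .$$
Since $a\tr\Xi_T=\det F_T-a^2-\det\Xi_T$ and $\tau/a=\beta(p'-p)$, it follows that
$$\Theta\geq ng(a)+\beta(p'-p)\sum_T(\det F_T-a^2)-C(m+\Ee)\log L .$$

We insert this in (\ref{split}) and apply (\ref{stab}). If $\gamma$ is small, the resulting term $c\beta\Ee$ absorbs $C\Ee\log L$. Thus
$$-\log Z\geq n\big(\log\beta+g(a)\big)+\beta|\Tt|\big(W(a\II)+pa^2\big)-\beta p\sum_T\det F_T-Cm\log L .$$
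By (P1)--(P3), $\sum_T\det F_T\leq2L^2$ and $|\Tt|\geq2n$. As $p>0$ and $\varphi(a)+2pa^2=0$, the right side is at least $\beta\eps n-2\beta pL^2-Cm\log L$. This proves (\ref{ZG}).

Every configuration with pattern $G$ comes from at least one realization of $G$. So the $d\omega$-integral over these configurations is at most the Lebesgue integral over the realizations. On a realization, Lemma \ref{energy} and $\eps\leq c_1$ give
$$H-c_1m\geq\sum_T\widetilde W(\nabla_TX)-\eps n+c_1m .$$
Integrate over the free positions by (\ref{ZG}), then over the frozen ones, and sum over the patterns by Lemma \ref{count}. The integral in the statement is at most
$$e^{2\beta pL^2}\sum_{m\geq0}\big(L^Ce^{-\beta c_1}\big)^m .$$
For small $\gamma$ and large $\beta$ the sum is at most $2$.
\end{proof}

\begin{lemma}\label{lower}
If $\gamma$ is small enough, then for every configuration outside $\Lambda_L$,
$$\int_{\Lambda_L}e^{-\beta(H(\omega)+H_\partial)}\,d\omega\geq e^{2\beta pL^2-C\beta L}.$$
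\end{lemma}

\begin{proof}
Let $\omega^*$ consist of the points $4(e_1+e_2)+a(ie_1+je_2)$ with integers $0\leq i,j\leq(L-10)/a$. Its defects are its boundary points. Its pattern therefore has $m\leq CL$ and $n=L^2/a^2+O(L)$. We identify all its tangent planes with $\RR^2$.

Let $\Hh=\Hh_{a\II,s_0}$, and let $v$ have the centred law, with tilt $h$. Integration by parts gives $h=\EE\nabla\Hh(v)$. So $\langle h,v\rangle=\sum_T\Sigma_T:\nabla_Tv$, where the matrices $\Sigma_T=\EE\,\partial_AU(a\II,\nabla_Tv)$ are bounded. By (\ref{BL1}), $\langle h,v\rangle$ has variance at most $CL^2$. Together with (\ref{BL2}), this shows that for small $\gamma$ the event
$$\Omega=\Big\{|\langle h,v\rangle|\leq CL,\quad\max_T|\nabla_Tv|\leq\eta\sqrt\beta/2\Big\}$$
has probability at least $1/2$. By (\ref{Gamma}) and Proposition \ref{compare},
\begin{equation}\label{low1}
\int_\Omega e^{-\Hh(v)}dv\geq\tfrac12e^{-\Gamma(a\II)-CL}\geq e^{-ng(a)-C\beta L}.
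\end{equation}

Given $v\in\Omega$, move each free point $x$ of $\omega^*$ by $\beta^{-1/2}v_x$, and each frozen point by an arbitrary vector of length at most $\eta$. The interpolation of $\beta^{-1/2}v$, extended by zero, is $\eta$-Lipschitz on the plane. Hence the bonds of the new configuration $\omega$ are exactly the nearest neighbour pairs of $\omega^*$, and they have length $1+O(\eta)$. Also $\omega$ stays at distance at least $2$ from the complement of $\Lambda_L$, so $H_\partial=0$. The bond graph has four automorphisms, so each $\omega$ is obtained at most four times.

Up to an error $CL$ coming from the frozen points, $H(\omega)$ equals $\sum_T\widetilde W(a\II+\beta^{-1/2}\nabla_Tv)-\eps n$. By (P2), (P3) and $\sum_T\nabla_Tv=0$,
$$\beta H(\omega)\leq\beta n\big(2W(a\II)-\eps\big)+\Hh(v)+C\beta L .$$
The change of variables from $v$ to the free positions has Jacobian $\beta^{-n}$. By (\ref{low1}), the partition function is at least $\frac14(\pi\eta^2)^m\,e^{-\beta n\varphi(a)-C\beta L}$. Finally, $-n\varphi(a)=2pa^2n=2pL^2+O(L)$.
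\end{proof}

\subsection{Conclusion}
Let $\PP$ be a Gibbs state and $\omega$ the configuration in $\Lambda_L$. The quantity $-H_\partial$ is at most the number of bonds crossing the boundary. This number is at most $J\sum_iN_i^2$, the sum being over the $O(L)$ cells near the boundary. By Lemma \ref{ruelle},
\begin{equation}\label{bdry}
\EE\,H_\partial\geq-CL .
\end{equation}

By the Gibbs property and Lemmas \ref{upper} and \ref{lower},
$$\EE\,e^{\beta(H_\partial+c_1m(\omega))}\leq2e^{C\beta L}.$$
Jensen's inequality and (\ref{bdry}) give $\EE\,m(\omega)\leq CL$. A defect of the infinite configuration at distance more than $3/2$ from the complement of $\Lambda_L$ is a defect of $\omega$, and hence is frozen. Therefore
$$\rdef\leq C/L\leq Ce^{-\gamma\beta}.$$

It remains to bound $\rho$ from below. By Lemma \ref{energy}, $H(\omega)+\eps|\omega|\geq0$. Since $\int_{\Lambda_L}d\omega\leq e^{L^2}$, Lemma \ref{lower} gives
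$$\EE\,e^{\beta(H_\partial-\eps|\omega|)}\leq e^{L^2-2\beta pL^2+C\beta L}.$$
By Jensen's inequality, (\ref{bdry}) and (\ref{pbound}),
$$\eps\,\EE|\omega|\geq\frac\eps2L^2-\frac{L^2}\beta-CL\geq\frac\eps4L^2$$
for large $\beta$. The area of $\Lambda_L$ is less than $L^2$, so $\rho\geq1/4$. This proves Theorem \ref{th_def}, and with it Theorem \ref{th_main}. \qed

\end{document}
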